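\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\al}{{\bm\alpha}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Tabc}{T_{\mathbf a,\mathbf b,\mathbf c}}
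\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Forelli-Rudin type operators on homogeneous Siegel domains]
{$L^p$ boundedness of Forelli-Rudin type operators on homogeneous Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every homogeneous Siegel domain, every $1<p<\infty$ and every generalized power weight, we determine which Forelli-Rudin type operators are bounded on $L^p$. This gives the exact $L^p$ range of the Bergman projection of every such domain. The answer involves the dimensions of certain real algebraic subsets of Heisenberg groups, and it is not determined by the cone and the root multiplicities: in a continuous family of domains in $\C^7$, the critical exponent drops from $6$ to $11/2$.
\end{abstract}

\maketitle

\section{Introduction}

The operators studied here act on a homogeneous Siegel domain
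\[
D=\{Z=(\zeta,z)\in E\times V_\C:\ \rho(Z,Z)\in\Omega\},\qquad
\rho(Z,Z')=\frac{z-\bar z'}{2i}-\Phi(\zeta,\zeta'),
\]
where $\Omega\subset V$ is a homogeneous cone of rank $r$ and $\Phi$ is an $\Omega$-positive Hermitian map on $E$. Every bounded homogeneous domain has such a realization \cite{VGP}. For $\bs\in\R^r$ let $\Delta^\bs$ be the generalized power function of $\Omega$, continued holomorphically to $\Omega+iV$. Put $\Delta^\bs(Z,Z')=\Delta^\bs(\rho(Z,Z'))$ and $\Delta^\bs(Z)=\Delta^\bs(Z,Z)$. The Forelli-Rudin type operators of $D$ are
\[
\Tabc f(Z)=\Delta^{\mathbf a}(Z)\int_D\frac{\Delta^{\mathbf b}(Z')}{\Delta^{\bc}(Z,Z')}\,f(Z')\,dZ',
\qquad \mathbf a,\mathbf b,\bc\in\R^r,
\]
where $dZ'$ is Lebesgue measure and, initially, $f\in C_c(D)$. We ask when they are bounded on $L^p_\al=L^p(D,\Delta^\al(Z)\,dZ)$. Up to a constant factor, the weighted Bergman projection $\mathbf P_\al$ is one of them.

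In rank one the question goes back to Forelli and Rudin \cite{FR}. On the unit ball, Zhao and Zhou \cite{ZZ} have completed the description of all $L^p$-$L^q$ bounds. The diagonal case is the following theorem of Kures and Zhu \cite{KZ}, in the form given in \cite{ZZ}.

\begin{thma}
Let $1<p<\infty$ and $\alpha>-1$. On the unit ball of $\C^n$, the kernel $(1-|z|^2)^a(1-|w|^2)^b(1-\langle z,w\rangle)^{-c}$ defines a bounded operator on $L^p_\alpha$ exactly when $-pa<\alpha+1<p(b+1)$ and $c\le n+1+a+b$.
\end{thma}

On the ball the kernel may be replaced by its modulus. In higher rank this gives only part of the range \cite{BB,BT}, and cancellation has to be used, as B\'ekoll\'e, Bonami, Garrig\'os, Peloso and Ricci found for tubes over symmetric cones \cite{BBPR,BBGR}. Their range was extended to homogeneous cones by Nana and Trojan \cite{NT}, and to all homogeneous Siegel domains by Nana \cite{N}; see also \cite{BGN}. With the integers $m_j$ defined below, the result reads as follows.

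\begin{thmb}
If $\alpha_j>-1$ for all $j$, then $\mathbf P_\al$ is bounded on $L^p_\al$ whenever $\max(p,p')<3+2(\alpha_j+1)/m_j$ for all $j$ with $m_j>0$.
\end{thmb}

For tubes over Lorentz cones the sharp range follows from the decoupling theorem of Bourgain and Demeter \cite{BD}; see \cite{BN,BGN}. Calzi and Peloso \cite{CP2} describe this as essentially the only higher rank case in which it is known. They show that the general problem is equivalent to the problems of duality, atomic decomposition and boundary values for Bergman spaces. The explicit conditions in these works depend only on dimensions of root spaces. We solve the general problem, and the solution needs finer invariants.

To define them, recall from \cite{PS,RV} that a split solvable group $G=N\rtimes G_0$ of affine maps acts simply transitively on $D$. Its Lie algebra is $\g_0\oplus E\oplus V$, where
\[
\g_0=\mathfrak a\oplus\sum_{j<l}\g^-_{lj},\qquad E=\sum_jE_j,\qquad V=\sum_j\R\e_j\oplus\sum_{j<l}\g^+_{lj}.
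\]
Here $\R\e_j$, $E_j$ and $\g_{lj}^\pm$ are the root spaces of $\gamma_j$, $\gamma_j/2$ and $(\gamma_l\pm\gamma_j)/2$, for a basis $\gamma_1,\dots,\gamma_r$ of $\mathfrak a^*$. With $\e=\sum\e_j$ we have $\Omega=G_0\e$, and $\tau\mapsto\Delta^\bs(\tau\e)$ is the character of $G_0$ with differential $\sum s_j\gamma_j$. Set
\[
\mathfrak n_j=\R\e_j\oplus E_j\oplus\sum_{i<j}(\g^+_{ji}\oplus\g^-_{ji}),
\]
\[
W_j^\pm=\sum_{l>j}\g_{lj}^\pm,\qquad W_j^0=\sum_{l>j}\Big(E_l\oplus\sum_{i<j}(\g^+_{li}\oplus\g^-_{li})\Big).
\]
The Heisenberg group $N_j=\exp\mathfrak n_j$ acts on $W_j=W_j^-\oplus W_j^0\oplus W_j^+$ by $\Ad$. Define $\nu_j$, $m_j$ and $d_j$ by
\[
\dim\mathfrak n_j=2\nu_j-1,\qquad m_j=\dim W_j^\pm,\qquad d_j=1+\nu_j+m_j .
\]
All dimensions are real. For a real subspace $L\subset W_j$ and $n\in N_j$, put
\[
\ind_L(n)=\dim\big(L\cap\Ad(n)W_j^-\big)+\dim\big(L\cap\Ad(n)(W_j^-\oplus W_j^0)\big)-\dim L .
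\]
The sets $\Sigma_k(L)=\{n\in N_j:\ind_L(n)\ge k\}$ are real algebraic. Our invariants are
\[
\delta_{j,0}=2\nu_j,\qquad \delta_{j,k}=\max_L\dim\Sigma_k(L)\quad(1\le k\le m_j).
\]
For $k\ge1$ they are integers between $0$ and $\nu_j-1$. Finally, let
\[
\kappa_j(p)=
\begin{cases}
\nu_j+\dfrac{m_j}2,&1<p\le2,\\[2mm]
\displaystyle\max_{0\le k\le m_j}\frac{pm_j+(p-2)k+2\delta_{j,k}}4,&2\le p<\infty .
\end{cases}
\]

We can now state our results.

\begin{theorem}\label{thm:main}
Let $D$ be a homogeneous Siegel domain, $1<p<\infty$, and $\mathbf a,\mathbf b,\bc,\al\in\R^r$. The following two statements are equivalent.
\begin{itemize}
\item[(i)] $\Tabc$ is bounded on $L^p_\al$.
\item[(ii)] For $j=1,\dots,r$,
\[
\left\{\begin{aligned}
&c_j=a_j+b_j+d_j,\\
&\kappa_j(p)-pa_j<\alpha_j+d_j<p(b_j+d_j)-(p-1)\kappa_j(p').
\end{aligned}\right.
\]
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:proj}
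Let $1<p<\infty$ and $\alpha_j>-1-m_j/2$ for all $j$, so that the weighted Bergman space is nonzero. Then $\mathbf P_\al$ is bounded on $L^p_\al$ if and only if
\[
\max(p,p')<p_\al:=\min_{j:\,m_j>0}\ \min_{0\le k\le m_j}\frac{4(\alpha_j+d_j)+2k-2\delta_{j,k}}{m_j+k}.
\]
\end{theorem}

\begin{theorem}\label{thm:jump}
There is a continuous family $D_\theta\subset\C^7$, $0\le\theta\le\pi/4$, of homogeneous Siegel domains with the same cone and the same root multiplicities, whose unweighted Bergman projections are bounded on $L^p$ exactly for
\[
6/5<p<6\quad\text{if }\theta<\pi/4,\qquad\qquad 11/9<p<11/2\quad\text{if }\theta=\pi/4 .
\]
\end{theorem}

The core of the proof is Proposition \ref{prop:smoothing}, a local smoothing estimate in which the time variable runs over a Heisenberg group. When that group is $\R$, such estimates are the smoothing estimates for the Schr\"odinger equation in modulation spaces, which Schippa \cite{Sch} derived from \cite{BD}. We use no decoupling theorem. Instead we reduce the estimate to one for positive measures, and then, by an entropy argument, to linear subspaces.

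Several ingredients have earlier models. Averaging entropy over scales is in the spirit of Hochman and Shmerkin \cite{HS}. Submodularity for anisotropic boxes is central to the multislicing method of B\'enard and He; see \cite{BHZ}. The compactness argument in Proposition \ref{prop:class} is modelled on Furstenberg's microsets \cite{Fu}, and Lemma \ref{lem:BL} follows Bennett, Carbery, Christ and Tao \cite{BCCT}. A formula of a similar kind, for decoupling of quadratic forms, is due to Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}.

Section 2 contains the tools. The implications (ii)$\Rightarrow$(i) and (i)$\Rightarrow$(ii) of Theorem \ref{thm:main} are proved in Sections 3 and 4. In Section 5 we deduce Theorems \ref{thm:proj} and \ref{thm:jump} and compute the invariants for two classes of domains. Bounds from $L^p$ to $L^q$ with $p\ne q$ are not treated.

\section{Preliminaries}

\subsection{Integral formulas}

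Let $o=(0,i\e)$ and $\Phi(\zeta)=\Phi(\zeta,\zeta)$. The map $g\mapsto go$ identifies $G$ with $D$, and the left Haar measure $dg$ with $\Delta^{-\bd}(Z)\,dZ$. We write $\Delta^\bs(g)=\Delta^\bs(go)=\prod\Delta_j(g)^{s_j}$. The dual cone is $\Omega^*=G_0^*\e^*$, where $\e^*=\sum\e_j^*$ is the sum of the $\e_j$-coordinates. Put $\Delta_*^\bs(\tau^*\e^*)=\Delta^\bs(\tau)$. The invariant measure $d^*\xi$ on $\Omega^*$ is the image of the right Haar measure of $G_0$, and its density is a power $\Delta_*^\bs$.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(i)] If $c_j>m_j/2$ for all $j$, then
\[
\Delta^{-\bc}(y)=C\int_{\Omega^*}e^{-2\langle\xi,y\rangle}\Delta_*^\bc(\xi)\,d^*\xi,\qquad y\in\Omega+iV.
\]
\item[(ii)] There is a holomorphic $F\ne0$ with $\int_G|F(go)|^p\Delta^\bs(g)\,dg<\infty$ if and only if $s_j>\nu_j+m_j/2$ for all $j$.
\item[(iii)] If $\alpha_j>-1-m_j/2$ for all $j$, then $\mathbf P_\al$ is a nonzero multiple of $T_{\mathbf 0,\al,\al+\bd}$.
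\end{itemize}
\end{lemma}

\begin{proof}
These are \cite[Propositions 2.19, 3.5 and 3.11]{CP1}, where our $(m_j)$ is called $\mathbf m'$.
\end{proof}

\subsection{The fibration over a ball}\label{ss:fib}

We drop the index $j=1$ from $\nu_j$, $m_j$, $W_j$ and $\delta_{j,k}$. Write $E=E_1\oplus E'$ and $V=\R\e_1\oplus U\oplus V'$, where $E'=W^0$ and $U=W^+$. The objects $V'$, $G_0'$, $\Omega'$, $\e'$ and $\bs'$ are formed with the indices $2,\dots,r$. The following facts belong to the structure theory in \cite{PS,RV}.

(a) The group $\exp W^-$ is abelian. Its elements $\tau_v$, $v\in U$, act trivially on $E'$ and on $E/E'$, and
\[
\tau_v(y_1\e_1+u+y')=y_1\e_1+(u+y_1v)+\big(y'+2Q(u,v)+y_1Q(v)\big).
\]
Here $Q$ is symmetric and bilinear, and $Q(v)=Q(v,v)\in\overline{\Omega'}\setminus\{0\}$ for $v\ne0$. The points of $\Omega$ and $\Omega^*$ have unique representations
\[
y=\tau_v(y_1\e_1+y'),\qquad \xi=\xi_1\e_1^*+\tau_v^*\xi',
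\]
with $y_1,\xi_1>0$, $y'\in\Omega'$ and $\xi'\in\Omega'^*$, where $\xi'$ is extended by zero to $\R\e_1\oplus U$. In these coordinates $\Delta^\bs(y)=y_1^{s_1}\Delta^{\bs'}(y')$ and $\Delta_*^\bs(\xi)=\xi_1^{s_1}\Delta_*^{\bs'}(\xi')$. The Jacobian of $(\xi_1,v,\xi')\mapsto\xi$ depends only on $\xi'$.

(b) The group $H=\exp(W\oplus V')$ is nilpotent of step at most two, and $V'$ is central in it. We write its elements as $x=(w,y)$ in exponential coordinates, and $w$ for $(w,0)$. The orbit of $o$ under $G'=H\rtimes G_0'$ is the fibre $D'=D\cap\{\zeta_1=0,\ z_1=i\}$, which is given by
\[
\operatorname{Im}z'-\Phi(\zeta')-Q(\operatorname{Im}u)\in\Omega'.
\]
Replacing $z'$ by $z'+\frac i2Q(u,u)$ turns $D'$ into the Siegel domain of $G'$, of rank $r-1$, with $H$ in the role of $N$. Its spaces $\mathfrak n_j$ and $W_j$, $2\le j\le r$, are those of $D$. The restriction of $\Delta^\bs(Z,Z')$ to $D'$ is the function $\Delta^{\bs'}(Z,Z')$ of $D'$.

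(c) Let $\vt_t\in\exp\mathfrak a$ satisfy $\Delta^\bs(\vt_t)=e^{-s_1t}$. The group $G_1=\{n\vt_t:n\in N_1,\ t\in\R\}$ has left Haar measure $e^{\nu t}dn\,dt$, and $G=G_1\ltimes G'$. It commutes with $G_0'$ and with $V'$. Fix $\xi_0\in\Omega'^*$. Then $\Ad(G_1)$ preserves the symplectic form $\omega=\langle\xi_0,[\cdot,\cdot]\rangle$ on $W$. The symplectic complement of $W^-$ is $W^-\oplus W^0$, and $\Ad(\vt_t)$ equals $e^{t/2},1,e^{-t/2}$ on $W^-,W^0,W^+$.

We give $N_1$ the left invariant Kor\'anyi metric, $|\exp(\zeta+x_1\e_1)|=(|\zeta|^4+x_1^2)^{1/4}$, where $\Phi(\zeta)=|\zeta|^2\e_1$. Conjugation by $\vt_t$ multiplies distances by $e^{-t/2}$ and measure by $e^{-\nu t}$. So $N_1$ has Hausdorff dimension $2\nu=\delta_0$. Let $\cB_1$ and $\cB$ be the closed balls of radii $1$ and $2$ about the identity. We fix an inner product on $W$, and for $g\in G_1$ we define a positive operator $P_g$, of determinant one, by
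\[
\langle P_gw,w\rangle=|\Ad(g)^{-1}w|^2 .
\]

\begin{lemma}\label{lem:sigma}
Let $L\subset W$ be a subspace and $1\le k\le m$.
\begin{itemize}
\item[(i)] The set $\Sigma_k(L)$ is defined by polynomial equations whose degrees are bounded independently of $L$. Moreover $\ind_L\le\ind_{L\cap L^\omega}\le m$.
\item[(ii)] If $n,n'\in\Sigma_k(L)$, then $n^{-1}n'=\exp\zeta$ with $\zeta\in E_1$, and the alternating form $\omega([\zeta,\cdot],[\zeta,\cdot])$ on $W^-$ has nullity at least $k$.
\item[(iii)] The projection to $E_1$ maps $\Sigma_k(L)$ isometrically onto a semialgebraic set of the same dimension. Moreover $0\le\delta_k\le\nu-1$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $\dim L-\ind_L(n)$ is the rank of the direct sum of the maps $L\to W/W^-$ and $L\to W/(W^-\oplus W^0)$ induced by $\Ad(n)^{-1}$. So $\Sigma_k(L)$ is defined by minors. Let $X_n$ and $Y_n$ be the sets of $w\in W^-$ for which $\Ad(n)w$ lies in $L$ and in $L^\omega$, respectively. Computing the rank of $\omega$ on $L\times\Ad(n)W^-$ from both sides gives
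\[
\ind_L(n)=\dim X_n+\dim Y_n-m .
\]
When $L$ is replaced by $L\cap L^\omega$, these two spaces are replaced by $X_n\cap Y_n$ and a space containing $X_n+Y_n$. This proves (i).

In (ii) we may assume, by symmetry, that $\dim X_n+\dim Y_{n'}\ge m+k$. Write $n^{-1}n'=\exp(\zeta+x_1\e_1)$. The bilinear form
\[
\omega(w,\Ad(n^{-1}n')w')=x_1\,\omega(w,[\e_1,w'])-\tfrac12\omega([\zeta,w],[\zeta,w'])
\]
on $W^-$ vanishes on $X_n\times Y_{n'}$, so its rank is at most $m-k$. Take $w=w'\ne0$ in $X_n\cap Y_{n'}$. If $\exp w=\tau_v$, then $\omega(w,[\e_1,w])=-2\langle\xi_0,Q(v)\rangle\neq0$. Hence $x_1=0$, and (ii) follows.

By (ii), the projection to $E_1$ is an isometry on $\Sigma_k(L)$. Applied to triples of points, (ii) shows that the image lies in a translate of a subspace that is isotropic for $\operatorname{Im}\Phi$. Thus $\delta_k\le\nu-1$. Finally, $\Sigma_m(W^-)$ contains the identity.
\end{proof}

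The kernel that transports functions from one fibre to another is
\[
K_{\xi'}(Z,Z')=\int_Ue^{-2\langle\tau_v^*\xi',\rho(Z,Z')\rangle}\,dv,\qquad \xi'\in\Omega'^*,\quad Z,Z'\in D.
\]

\begin{lemma}\label{lem:kernel}
\begin{itemize}
\item[(i)] The kernel $K_{\xi'}$ is positive definite, and
\[
K_{\xi'}(gZ,gZ')=\Delta_1(g)^{-m/2}K_{\xi'}(Z,Z'),\qquad g\in HG_1.
\]
Also $K_{\xi'}(o,wo)=Ce^{-q(w)}$, where $q$ is a positive definite quadratic form on $W$.
\item[(ii)] There is a smooth function $C(\xi')>0$ such that
\[
\int_WK_{\xi'}(Z,wo)K_{\xi'}(wo,Z')\,dw=C(\xi')K_{\xi'}(Z,Z').
\]
\item[(iii)] For real $\phi\in C_c^\infty(\Omega'^*)$ put $\cK_\phi=(2\pi)^{-\dim V'}\int\phi(\xi')C(\xi')^{-1}K_{\xi'}\,d\xi'$. Then $x\mapsto\cK_\phi(xZ,Z')$ is rapidly decreasing on $H$, locally uniformly in $Z$ and $Z'$, and
\begin{align}
&\int_H\cK_\phi(Z,xo)\cK_{\phi'}(xo,Z')\,dx=\cK_{\phi\phi'}(Z,Z'),\label{eq:semi}\\
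&\int_H|\cK_\phi(x\vt_to,o)|\,dx\le Ce^{mt/2},\qquad t\ge0.\label{eq:L1}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
Since $\tau_v^*\xi'\in\overline{\Omega^*}$, the integrand defining $K_{\xi'}$ is positive definite. The function $\rho$ is invariant under $N$. The map $\tau_{v'}$ translates the variable $v$, and $\vt_t$ replaces it by $e^{-t/2}v$. This gives the transformation law. Let $\rho_1,\rho_U,\rho'$ be the components of $\rho$. The Gaussian integral equals a positive function of $\xi'$ times
\[
\rho_1^{-m/2}\exp\big(-2\langle\xi',\rho'-Q(\rho_U)/\rho_1\rangle\big).
\]
On $D'$ we have $\rho_1=1$, and $\rho'-Q(\rho_U)$ is the function $\rho$ of the Siegel domain $D'$. This gives the last assertion of (i).

The points of $Ho$ are
\begin{equation}\label{eq:points}
Z^*=(\eta,\ y+i\Phi(\eta)+i\tau_{v'}\e),\qquad \eta\in E',\ y\in U\oplus V',\ v'\in U,
\end{equation}
and $d\eta\,dy\,dv'$ is a Haar measure of $H$. For $Z=(\zeta,z)$ and $\xi=\xi_1\e_1^*+\tau_v^*\xi'$ with $\xi_1\ge0$, we have
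\begin{equation}\label{eq:exp}
\begin{aligned}
-2\rho(Z,Z^*)&=iz-iy-\tau_{v'}\e-\Phi(\eta)+2\Phi(\zeta,\eta),\\
\langle\xi,\tau_{v'}\e\rangle&=\xi_1+\langle\xi',\e'+Q(v+v')\rangle .
\end{aligned}
\end{equation}
The integral in (ii) is an integral over $H/V'$, so we take $y\in U$ and $\xi_1=0$. The map $v\mapsto\tau_v^*\xi'|_U$ is a linear isomorphism. Hence Plancherel's theorem in $y$ identifies the variables $v$ of the two factors. The integral in $v'$ then gives a function of $\xi'$ alone. Finally, $\langle\tau_v^*\xi',\Phi(\zeta,\tilde\zeta)\rangle$ is the positive definite form $\langle\xi',\Phi\rangle$ evaluated at the $E'$-components of $\tau_v\zeta$ and $\tau_v\tilde\zeta$. So the integral in $\eta$ is the reproducing formula of a Fock space on $E'$. This proves (ii).

Let $x\in H$ have the coordinates $(\eta,y,v')$. As a function of $y$, $\cK_\phi(xZ,Z')$ is the Fourier transform, in the variables $(\tau_v^*\xi'|_U,\xi')$, of a cutoff in $\xi'$ times the exponential of a polynomial in $v,\xi',v',\eta$. We have
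\[
2\operatorname{Re}\rho(Z,Z')=\rho(Z,Z)+\rho(Z',Z')+\Phi(\zeta-\zeta').
\]
At $(xZ,Z')$, the pairings of these three terms with $\tau_v^*\xi'$ are bounded below by multiples of $|v+v'|^2$, $|v|^2$ and $|\eta+O(1+|v|+|v'|)|^2$. So the real part of the polynomial is at most $C-c(|v|^2+|v'|^2+|\eta|^2)$, and integration by parts gives the rapid decrease. Now \eqref{eq:semi} follows from (ii) and Plancherel's theorem on $V'$. For $Z=\vt_to$ and $Z'=o$ the polynomial is
\[
-\langle\xi',2\e'+Q(v)+e^{-t}Q(v+v')+\Phi(\eta)\rangle.
\]
The kernel is therefore $O((1+|y|+|\eta|+e^{-t/2}|v'|)^{-M})$ for every $M$, which gives \eqref{eq:L1}.
\end{proof}

\subsection{Test functions}

Let $\cS(D)$ be the space of holomorphic functions on $D$ that are $O((1+|z|)^{-M})$ for all $M$ and have the form $F(\zeta,z)=\int\widehat F(\xi,\zeta)e^{i\langle\xi,z\rangle}d\xi$, with $\xi$ ranging over a compact subset of $\Omega^*$. For $\phi\in C^\infty(\Omega^*)$ let $\phi(\partial)$ be multiplication of $\widehat F$ by $\phi$. The space $\cS(D)$ is preserved by these multipliers and by $G$, and restriction maps it into $\cS(D')$. Given $p$ and $\bs$, put
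\[
\cV_\phi F(g)=[\phi(\partial)(F\circ g)](o),\qquad
\cN_\phi(F)=\Big(\int_G|\cV_\phi F(g)|^p\Delta^\bs(g)\,dg\Big)^{1/p}.
\]
Thus $\cN_1$ is a weighted Bergman norm. A \emph{window} is a function $0\le\psi\in C_c^\infty(\Omega^*)$ with $\int_{G_0}\psi(\tau^*\xi)\,d\tau=1$. By left invariance of $d\tau$, this integral does not depend on $\xi\in\Omega^*$. For a window, $\cN_\psi$ is a continuous version of the Besov norms of \cite{BBGR,CP1}.

\begin{lemma}\label{lem:window}
Let $\psi$ be a window. Suppose that all derivatives of $\phi$ grow at most polynomially, and that $\Delta_1(\tau),\dots,\Delta_r(\tau)$ are bounded below on $\{\tau:\phi(\tau^*\e^*)\ne0\}$. Then $\cN_\phi(F)\le C\cN_\psi(F)$ for $F\in\cS(D)$.
\end{lemma}

\begin{proof}
Let $\tilde\psi\in C_c^\infty(\Omega^*)$ equal $1$ on the support of $\psi$, and write
\[
\tilde\psi(\xi)\phi(\tau^*\xi)e^{\langle\xi,\e-\tau\e\rangle}=\int_VM_\tau(y)e^{i\langle\xi,y\rangle}dy .
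\]
Comparing Fourier transforms gives
\[
\cV_\phi F(g)=\int_{G_0}\int_VM_\tau(y)\,\cV_\psi F(g\tau^{-1}\exp y)\,dy\,d(\tau^{-1}).
\]
Right translation by $\tau^{-1}\exp y$ multiplies the norm of $L^p(\Delta^\bs dg)$ by a character $\Delta^{\mathbf t}(\tau)$. Since $\tau$ preserves $\Omega$, its norm on $V$ is at most $C\langle\e^*,\tau\e\rangle$. Hence $\|M_\tau\|_1\le Ce^{-c\langle\e^*,\tau\e\rangle}$. Also $M_\tau=0$ unless all $\Delta_j(\tau)\ge c$, so we may increase the components of $\mathbf t$ at will. Minkowski's inequality and Lemma \ref{lem:known}(i) finish the proof.
\end{proof}

\subsection{Information and submodular functions}

Let $\mu$ be a compactly supported probability measure on $W$, and let $P>0$. We denote by $I_\mu(P)$ the mutual information between a point $w$ with law $\mu$ and the observation $P^{1/2}w+\Gamma$, where $\Gamma$ is an independent standard Gaussian vector. For a finite measure $\lambda$ put $\KL(\mu\|\lambda)=\int\log(d\mu/d\lambda)\,d\mu$. We use the chain rule and the data processing inequality, for which see \cite{CT}.

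\begin{lemma}\label{lem:info}
The function $\varphi=I_\mu$ satisfies
\begin{align}
&0\le\varphi(P')-\varphi(P)\le\tfrac12\log(\det P'/\det P),&&P\le P',\label{eq:C1}\\
&\varphi(P+P'+P'')+\varphi(P)\le\varphi(P+P')+\varphi(P+P''),&&P',P''\ge0.\label{eq:C2}
\end{align}
It differs by at most $C(W)$ from the entropy of $\mu$ on the image under $P^{-1/2}$ of the partition into unit cubes. If $\mu=\sum_{i=1}^Mp_i\mu_i$ is a convex combination, then $I_\mu(P)-\sum p_iI_{\mu_i}(P)$ is nondecreasing in $P$, and
\begin{equation}\label{eq:mix}
0\le I_\mu(P)-\sum p_iI_{\mu_i}(P)\le\sum p_i\KL(\mu_i\|\mu)\le\log M.
\end{equation}
\end{lemma}

\begin{proof}
Up to a constant, $I_\mu(P)-\frac12\log\det P$ is the differential entropy of $w+P^{-1/2}\Gamma$. Adding independent noise increases this entropy and decreases the information, which gives \eqref{eq:C1}. Several observations with independent noises carry the same information as one observation whose operator is the sum. They are conditionally independent given $w$, so the information added by one of them decreases when another is already known. This is \eqref{eq:C2}.

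The cube containing $P^{1/2}w$ has bounded entropy given the observation, and the mutual information given the cube is bounded. This proves the second assertion. The difference in \eqref{eq:mix} is the mutual information between the index $i$ and the observation, while $\sum p_i\KL(\mu_i\|\mu)$ is that between $i$ and $w$. The remaining assertions follow by data processing.
\end{proof}

Note that \eqref{eq:C1} implies
\begin{equation}\label{eq:lip}
|\varphi(P)-\varphi(P')|\le\ell\dim W\qquad\text{if } e^{-\ell}P\le P'\le e^\ell P.
\end{equation}

A \emph{rank function} is a real function $h$ on the subspaces of $W$ such that $h(0)=0$,
\[
h(X+X')+h(X\cap X')\le h(X)+h(X'),
\]
and $0\le h(X')-h(X)\le\dim X'-\dim X$ for $X\subset X'$. Each subspace $Y$ gives a rank function $h_Y(X)=\dim(X+Y)-\dim Y$.

\begin{lemma}\label{lem:BL}
Let $X_1,\dots,X_M$ be subspaces, let $p_0,\dots,p_M\ge0$, and put $\cE(h)=p_0h(W)-\sum_{i\ge1}p_ih(X_i)$. Then $\cE(h)\le\max_Y\cE(h_Y)$ for every rank function $h$.
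\end{lemma}

\begin{proof}
We use induction on $\dim W$. The difference $\cE(h)-\max_Y\cE(h_Y)$ is a concave piecewise linear function on the simplex $\sum_{i\ge0}p_i=1$. It suffices to treat an extreme point of the set where it is largest.

\emph{Case I: some $Y\ne0,W$ attains $\max_Y\cE(h_Y)$.} By submodularity,
\begin{align*}
\cE(h)\le{}&\Big[p_0h(Y)-\sum p_ih(X_i\cap Y)\Big]\\
&+\Big[p_0\big(h(W)-h(Y)\big)-\sum p_i\big(h(X_i+Y)-h(Y)\big)\Big].
\end{align*}
Apply the induction hypothesis in $Y$ and in $W/Y$. The first bracket is at most its value at $h_{Y'}$ for some $Y'\subset Y$, and that value is $\cE(h_{Y'})-\cE(h_Y)\le0$. The second is at most $\cE(h_{Y''})$ for some $Y''\supset Y$.

\emph{Case II: only $0$ or $W$ attains the maximum.} We have $\cE(h_W)=0$. If three of the $p_i$ were positive, we could move them in both directions along a segment of the simplex on which $\cE(h_0)$ is constant. Our function would be locally affine there, hence locally constant, contrary to extremality. So at most two of the $p_i$ are positive. If $p_0=0$, then $\cE(h)\le0$. Otherwise, for one index $i$,
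\[
\cE(h)=p_0\big(h(W)-h(X_i)\big)+(p_0-p_i)h(X_i)\le\max\{\cE(h_{X_i}),\cE(h_0)\}.\qedhere
\]
\end{proof}

\section{Proof of sufficiency}

In the first two subsections $\sigma>0$ is fixed, and
\[
\beta=\max_{0\le k\le m}\frac{\sigma k+\delta_k}2-\nu\ \ge0 .
\]

\subsection{An estimate for submodular functions}

Let $\cC$ be the set of functions $\varphi$ of $P>0$ that satisfy \eqref{eq:C1}, \eqref{eq:C2} and
\begin{equation}\label{eq:C3}
\varphi(e^sP)=\varphi(P)+\varphi(e^sI),\qquad s\in\R.
\end{equation}
In particular $\varphi(I)=0$, and $\varphi(e^sI)$ is linear in $s$. By \eqref{eq:lip}, $\cC$ is compact for locally uniform convergence. If $\varphi\in\cC$ and $S$ is invertible, then $P\mapsto\varphi(S^*PS)-\varphi(S^*S)$ belongs to $\cC$.

\begin{proposition}\label{prop:class}
For $\eps>0$, $t\ge0$ and $\varphi\in\cC$,
\[
\int_\cB e^{-\sigma\varphi(P_{n\vt_t})}\,dn\le C_\eps e^{(\beta+\eps)t}.
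\]
\end{proposition}

\begin{proof}
In the first three steps $\varphi$ is fixed.

\emph{Step I: asymptotic slopes.} Let $\Pi_X$ be the orthogonal projection onto $X$. For $X\subset X'$ and $s,t\ge0$ we claim that
\begin{equation}\label{eq:super}
\varphi(e^{s\Pi_X+t\Pi_{X'}})\ge\varphi(e^{s\Pi_X})+\varphi(e^{t\Pi_{X'}}).
\end{equation}
Indeed, apply \eqref{eq:C2} with $P=e^{t\Pi_{X'}}$, $P+P'=e^{s\Pi_X+t\Pi_{X'}}$ and $P+P''=e^tI$. Then $P+P'+P''=e^te^{s\Pi_X}$, and \eqref{eq:C3} gives the claim.

Taking $X=X'$ gives superadditivity, so the limit
\[
h(X)=\lim_{t\to\infty}\frac2t\,\varphi(e^{t\Pi_X})
\]
exists. By \eqref{eq:lip}, we may replace $e^{t\Pi_X}$ here by $I+e^tP$ for any fixed $P\ge0$ with range $X$. Hence \eqref{eq:C1}, and \eqref{eq:C2} applied to $I+e^t\Pi_{X\cap X'}$, $e^t\Pi_X$ and $e^t\Pi_{X'}$, show that $h$ is a rank function.

For $n\in N_1$ let $X_n\subset X_n'$ be the orthogonal complements of $\Ad(n)(W^-\oplus W^0)$ and $\Ad(n)W^-$. Put
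\[
\Xi(n)=h(W)-h(X_n)-h(X'_n)\le m.
\]
For fixed $n$, the operator $P_{n\vt_t}$ is comparable to $e^{-t}e^{t\Pi_{X_n}+t\Pi_{X'_n}}$, uniformly in $t\ge0$. So \eqref{eq:super} gives
\begin{equation}\label{eq:slope}
\liminf_{t\to\infty}t^{-1}\varphi(P_{n\vt_t})\ge-\Xi(n)/2 .
\end{equation}

\emph{Step II: for $1\le k\le m$, the set $\{\Xi>k-1\}$ has Hausdorff dimension at most $\delta_k$.} By Lemma \ref{lem:sigma}(iii), it is enough to cover $\{\Xi\ge k-1+\eta\}$ by finitely many sets $\Sigma_k(L)$, for each $\eta>0$. Suppose that this is impossible. We choose points $n_1,n_2,\dots$ in this set as follows. For each subset of $\{n_1,\dots,n_i\}$ that lies in some $\Sigma_k(L)$, select one such $\Sigma_k(L)$. Then take $n_{i+1}$ outside all the selected sets.

Let $\mathcal P$ be a finite-dimensional space of polynomials that contains the equations of all the $\Sigma_k(L)$. Among the $n_i$ lying in a given $\Sigma_k(L)$, each one admits a polynomial in $\mathcal P$ that vanishes at its predecessors but not at the point itself. So there are at most $\dim\mathcal P$ of them.

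When $h$ is replaced by $h_Y$, the number $\Xi(n)$ becomes $\ind_L(n)$ with $L=Y^\perp$. Lemma \ref{lem:BL} therefore gives
\[
M(k-1+\eta)\le\sum_{i=1}^M\Xi(n_i)\le\max_L\sum_{i=1}^M\ind_L(n_i)\le M(k-1)+m\dim\mathcal P,
\]
which is false for large $M$.

\emph{Step III: a covering.} We claim that $\cB$ is covered by finitely many open balls, with centres $n_i$ and radii $e^{-t_i/2}$, $t_i\ge1$, such that
\begin{equation}\label{eq:cover}
\sum_i\exp\big(-(\nu+\beta+\eps)t_i-\sigma\varphi(P_{n_i\vt_{t_i}})\big)<1 .
\end{equation}
Put $O_0=\{\Xi\le0\}$, and $O_k=\{k-1<\Xi\le k\}$ for $1\le k\le m$. By \eqref{eq:slope}, $O_k$ is the union over integers $l\ge1$ of its subsets $O_{k,l}$ on which $-\sigma\varphi(P_{n\vt_t})\le(\sigma k+\eps)t/2$ for all $t\ge l$. A ball with centre in $O_{k,l}$ and radius $R\le e^{-l/2}$ contributes at most $R^{\delta_k+\eps}$ to \eqref{eq:cover}. Since $O_{k,l}$ has dimension at most $\delta_k$, it has a countable cover by such balls with arbitrarily small total contribution. Combining these covers and using the compactness of $\cB$ proves the claim.

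\emph{Step IV: uniformity.} Condition \eqref{eq:cover} is open in $\varphi$. So finitely many covers serve all of $\cC$, and in them all $t_i$ are at most some $t_*$. Let $\Theta(t)$ be $e^{-(\beta+\eps)t}$ times the supremum over $\cC$ of the integral in the proposition. It is locally bounded by \eqref{eq:lip}. On the $i$th ball write $n\vt_t=n_i\vt_{t_i}n'\vt_{t-t_i}$, where $n'\in\cB$ and $dn=e^{-\nu t_i}dn'$. The invariance of $\cC$ and \eqref{eq:cover} give $\Theta(t)\le\sup_{0\le s\le t-1}\Theta(s)$ for $t\ge t_*$. Hence $\Theta$ is bounded.
\end{proof}

\subsection{An estimate for positive measures}

We shall use the following iteration twice.

\begin{lemma}\label{lem:iterate}
Let $\Psi\ge0$ be a measurable function on $G_1$ with $\Psi(gg')\le\Theta(g')\Psi(g)$, where $\Theta$ is locally bounded. Suppose that, for some $t_0>0$ and $\beta'\ge0$,
\[
\int_\cB\Psi(gn\vt_{t_0})\,dn\le|\cB_1|\,e^{\beta't_0}\Psi(g),\qquad g\in G_1.
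\]
Then $\int_\cB\Psi(gn\vt_t)\,dn\le Ce^{\beta't}\Psi(g)$ for $t\ge0$, where $C$ depends only on $\Theta$ and $t_0$.
\end{lemma}

\begin{proof}
For $n'\in\cB_1$ we have $\cB_1\subset\cB\,\vt_{t_0}n'\vt_{-t_0}$. Thus
\[
|\cB_1|\int_{\cB_1}\Psi(gn\vt_{t+t_0})\,dn\le\int_\cB\int_{\cB_1}\Psi(gn\vt_{t_0}n'\vt_t)\,dn'\,dn .
\]
Induction gives the estimate with $\cB_1$ in place of $\cB$ when $t$ is a multiple of $t_0$. The bound by $\Theta$ and a finite covering of $\cB$ give the general case.
\end{proof}

Let $B$ be the unit ball of $W$.

\begin{proposition}\label{prop:measure}
For $\eps,R>0$, $t\ge0$ and every finite, compactly supported positive measure $\lambda$ on $W$,
\[
\int_\cB\int_W\lambda\big(w+R\Ad(n\vt_t)B\big)^{1+\sigma}dw\,dn\le C_\eps e^{(\beta+\eps)t}\int_W\lambda(w+RB)^{1+\sigma}dw .
\]
\end{proposition}

\begin{proof}
By dilation we may take $R=1$, and we assume $\lambda\neq0$. For $J\ge1$ put
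\[
\bar I_\mu(P)=\frac1J\int_0^JI_\mu(e^sP)\,ds,\qquad \varphi_\mu(P)=\bar I_\mu(P)-\bar I_\mu(I),
\]
\[
\Psi(g)=\sup_\mu\exp\big(-(1+\sigma)\KL(\mu\|\lambda)-\sigma\bar I_\mu(P_g)\big).
\]
The supremum is over probability measures $\mu\ll\lambda$ with $\KL(\mu\|\lambda)<\infty$.

\emph{Step I: the size of $\Psi$.} By Lemma \ref{lem:info}, $\bar I_\mu(P_g)$ differs by $O(J)$ from the entropy of $\mu$ on a partition into cells $O$ of shape $\Ad(g)B$. With that entropy in place of $\bar I_\mu(P_g)$, Jensen's inequality shows that the supremum equals $\sum_O\lambda(O)^{1+\sigma}$. It is attained when $\mu$ is proportional to $\lambda$ on each cell and $\mu(O)$ is proportional to $\lambda(O)^{1+\sigma}$. Hence
\begin{equation}\label{eq:Psi}
C_J^{-1}\Psi(g)\le\int_W\lambda(w+\Ad(g)B)^{1+\sigma}dw\le C_J\Psi(g).
\end{equation}

\emph{Step II: the effect of averaging.} The functions $\varphi_\mu$ satisfy \eqref{eq:C1} and \eqref{eq:C2}. By \eqref{eq:lip}, they satisfy \eqref{eq:C3} with an error $O_{s,P}(1/J)$ that is uniform in $\mu$. So every sequence of them with $J\to\infty$ has a subsequence converging to an element of $\cC$. By Proposition \ref{prop:class}, for fixed $t$ and all large $J$,
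\begin{equation}\label{eq:allmu}
\sup_\mu\int_\cB e^{-\sigma\varphi_\mu(P_{n\vt_t})}dn\le2C_\eps e^{(\beta+\eps)t}.
\end{equation}
Next let $\mu=\sum_{i=1}^Mp_i\mu_i$ and $e^{-\ell}I\le P\le e^\ell I$. The difference in \eqref{eq:mix} is monotone, so its value at $e^sP$ lies between its values at $e^{s-\ell}I$ and $e^{s+\ell}I$. Averaging in $s$, we obtain
\begin{equation}\label{eq:affine}
\Big|\varphi_\mu(P)-\sum p_i\varphi_{\mu_i}(P)\Big|\le\frac{\ell\log M}J .
\end{equation}

\emph{Step III: one step of the iteration.} We claim that, for $J\ge J(t,\eps)$,
\begin{equation}\label{eq:onestep}
\int_\cB\Psi(n\vt_t)\,dn\le C'_\eps e^{(\beta+\eps)t}\Psi(1),
\end{equation}
with $C'_\eps$ independent of $t$, $J$ and $\lambda$. Divide $\cB$ into $M=M(t)$ sets, of measures $\pi_i>0$, on each of which $P_{n\vt_t}$ is within a factor $2$ of a fixed $P_i$. By \eqref{eq:lip}, it suffices to bound
\[
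S=\sum_i\pi_i\exp\big(-(1+\sigma)\KL(\mu_i\|\lambda)-\sigma\bar I_{\mu_i}(P_i)\big)
\]
for arbitrary admissible $\mu_i$. Write the $i$th term as $p_iS$. Put $\mu=\sum p_i\mu_i$, $f_i=p_i\,d\mu_i/d\mu$ and
\[
\mathcal I=\sum p_i\KL(\mu_i\|\mu)=\int\sum f_i\log(f_i/p_i)\,d\mu.
\]
Then $\sum f_i=1$ and $\sum p_i\KL(\mu_i\|\lambda)=\KL(\mu\|\lambda)+\mathcal I$. By \eqref{eq:mix}, $\sum p_i\bar I_{\mu_i}(I)\ge\bar I_\mu(I)-\mathcal I$. Therefore
\begin{align}
\log S&=\sum p_i\Big(\log\frac{\pi_i}{p_i}-(1+\sigma)\KL(\mu_i\|\lambda)-\sigma\bar I_{\mu_i}(P_i)\Big)\notag\\
&\le\log\Psi(1)+\int\sum f_i\log\frac{\pi_i}{f_i}\,d\mu-\sigma\sum p_i\varphi_{\mu_i}(P_i).\label{eq:logS}
\end{align}

Partition $W$ into at most $M'=(1+1/\eta)^M$ sets on which each $f_i$ oscillates by at most $\eta$. Let $\mu^w$ be the normalized restriction of $\mu$ to the set containing $w$. Replacing $f_i$ by its infimum on each set, we write $p_i\mu_i=f_i\mu$ as a nonnegative combination of the measures $\mu^w$, plus a positive remainder of mass at most $\eta$. Choose $\ell=\ell(t)$ with $e^{-\ell}I\le P_i\le e^\ell I$ for all $i$. By \eqref{eq:affine} and \eqref{eq:lip},
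\[
\Big|p_i\varphi_{\mu_i}(P_i)-\int f_i(w)\varphi_{\mu^w}(P_i)\,d\mu(w)\Big|\le2\eta\ell\dim W+\frac{\ell\log(M'+1)}J .
\]
This is at most $1/M$ if we take first $\eta$ small and then $J$ large, both depending only on $t$. Inserting it in \eqref{eq:logS} and using Jensen's inequality, we get
\begin{align*}
\log S&\le\log\Psi(1)+\sigma+\int\sum_if_i(w)\log\frac{\pi_ie^{-\sigma\varphi_{\mu^w}(P_i)}}{f_i(w)}\,d\mu(w)\\
&\le\log\Psi(1)+\sigma+\int\log\Big(\sum_i\pi_ie^{-\sigma\varphi_{\mu^w}(P_i)}\Big)d\mu(w).
\end{align*}
Now \eqref{eq:allmu} gives \eqref{eq:onestep}.

\emph{Step IV: conclusion.} Choose $t_0$ with $C'_\eps\le|\cB_1|e^{\eps t_0}$, and then fix $J=J(t_0,\eps)$. Apply \eqref{eq:onestep} to the images of $\lambda$ under $\Ad(g)^{-1}$. Together with \eqref{eq:lip}, this verifies the hypotheses of Lemma \ref{lem:iterate} with $\beta'=\beta+2\eps$. That lemma and \eqref{eq:Psi} prove the proposition.
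\end{proof}

We transfer this estimate to $H$ by using boxes on which $H$ is almost commutative. For $R\ge1$, $g\in G_1$ and a Radon measure $\lambda$ on $H$, put
\[
B_R=\{(w,y):|w|\le R,\ |y|\le R^3\},\qquad B_R^g=gB_Rg^{-1},
\]
\[
[\lambda]_{g,R}=\int_H\lambda(xB_R^g)^{1+\sigma}dx .
\]
For fixed $c$, the sets $B_{cR}$ and $B_RB_R$ are covered by a bounded number of left translates of $B_R$. Using one of them in place of $B_R$ thus increases $[\lambda]_{g,R}$ by at most a factor independent of $g$ and $R$.

\begin{corollary}\label{cor:H}
If $R\ge R(t)$, then $\int_\cB[\lambda]_{n\vt_t,R}\,dn\le C_\eps e^{(\beta+\eps)t}[\lambda]_{1,R}$.
\end{corollary}

\begin{proof}
Choose $\Lambda\ge1$ with $\Ad(g)B\subset\Lambda B$ for $g\in\cB\vt_t$, and let $R\ge\Lambda^2$. Put $O_c=\{|w|\le c\Lambda R,\ |y|\le cR^3\}$. The bracket of two vectors of length $O(\Lambda R)$ is $O(R^3)$. Hence $O_1B_R^g\subset O_c$, with $c$ independent of $t$ and $R$. For $x\in H$ let $\lambda_x$ be the projection to $W$ of the restriction of $\lambda(x\,\cdot)$ to $O_c$. Then
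\[
\lambda(xx'B_R^g)\le\lambda_x(w+R\Ad(g)B),\qquad x'=(w,y)\in O_1.
\]
On the other hand, $\lambda_x(w+RB)$ vanishes for $|w|>(c+1)\Lambda R$. For the remaining $w$ it is at most $\lambda(x(w,y)B_{c'R})$ whenever $|y|\le R^3$. Proposition \ref{prop:measure} gives
\[
\int_\cB\int_{O_1}\lambda(xx'B_R^{n\vt_t})^{1+\sigma}dx'\,dn\le C_\eps e^{(\beta+\eps)t}\int_{O_{c+1}}\lambda(xx'B_{c'R})^{1+\sigma}dx'.
\]
Integrate in $x$ and divide by $|O_1|$, which is comparable to $|O_{c+1}|$.
\end{proof}

\subsection{Estimates for holomorphic functions}

From now on $1<p<\infty$ and
\[
\beta=\kappa_1(p)-\nu-mp/4.
\]
For $p>2$ this agrees with the previous definition, with $\sigma=p/2-1$. When $r=1$, the group $H$ is trivial and the kernels $\cK_\phi$ are to be read as constants.

Fix real $\phi,\tilde\phi\in C_c^\infty(\Omega'^*)$ with $\tilde\phi\phi=\phi$. For $f\in L^p(H)$ and $g\in G_1$ put
\begin{equation}\label{eq:u}
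u(Z)=\int_H\cK_\phi(Z,xo)f(x)\,dx,\qquad u_g(x)=\Delta_1(g)^{m/4}u(gxo).
\end{equation}
By Lemma \ref{lem:kernel}, $\|u_1\|_p\le C\|f\|_p$ and $u(gZ)=\int_H\cK_{\tilde\phi}(Z,xo)u(gxo)\,dx$. Consequently
\begin{equation}\label{eq:transport}
u_{gg'}(x)=(u_g*K^{g'})(g'xg'^{-1}),\qquad K^g(x):=\Delta_1(g)^{m/4}\cK_{\tilde\phi}(xgo,o).
\end{equation}
In particular $\|u_{gg'}\|_p\le\|K^{g'}\|_1\|u_g\|_p$, and $\|K^{g'}\|_1$ is locally bounded. The product of the operator $f\mapsto f*K^g$ with its adjoint has the kernel $\cK_{\tilde\phi^2}(g^{-1}xgo,g^{-1}x'go)$, by \eqref{eq:semi}. Since conjugation by $g$ preserves $dx$, it follows that
\begin{equation}\label{eq:L2}
\|f*K^g\|_2\le C\|f\|_2\qquad\text{uniformly in }g\in G_1.
\end{equation}

\begin{proposition}\label{prop:smoothing}
For $\eps>0$, $t\ge0$ and $g\in G_1$,
\[
\int_\cB\|u_{gn\vt_t}\|_p^p\,dn\le C_\eps e^{(\beta+\eps)t}\|u_g\|_p^p .
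\]
\end{proposition}

\begin{proof}
\emph{Case I: $p\le2$.} Here $\beta=m(2-p)/4$. By \eqref{eq:L1}, $\|K^{\vt_t}\|_1\le Ce^{mt/4}$. Interpolation with \eqref{eq:L2} gives $\|u_{gn\vt_t}\|_p^p\le Ce^{\beta t}\|u_{gn}\|_p^p$, which suffices.

\emph{Case II: $p>2$.} Write $[f]_{g,R}$ for $[\,|f|^2dx\,]_{g,R}=\int_H\|f\|^p_{L^2(xB^g_R)}dx$. H\"older's inequality gives
\begin{equation}\label{eq:upper}
[f]_{g,R}\le|B_R|^{p/2}\|f\|_p^p .
\end{equation}
Let $f=u_g$, so that $f=f*K^1$. As $K^1$ decreases rapidly, $|f(x)|$ is at most the integral of $\|f\|_{L^2(xx'B_1)}$ against a fixed integrable function of $x'$. Hence
\begin{equation}\label{eq:lower}
\|f\|_p^p\le C[f]_{1,1}\le C[f]_{1,R}.
\end{equation}

Fix $t$. For $g'\in\cB\vt_t$, split $K^{g'}$ into its part $K_0$ on $B_R^{g'}$ and a remainder $K_\infty$. If $R$ is large in terms of $t$, then $(1+|B_R|^{1/2})\|K_\infty\|_1\le1$. By \eqref{eq:upper} and \eqref{eq:lower},
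\[
[f*K_\infty]_{g',R}\le\|f\|_p^p\le C[f]_{1,R}.
\]
By \eqref{eq:L2}, convolution with $K_0$ is bounded on $L^2$ independently of $t$ and $R$. In view of its support,
\[
\|f*K_0\|_{L^2(xB_R^{g'})}\le C\|f\|_{L^2(xB_R^{g'}B_R^{g'})}.
\]
Put $\Psi(g)=[u_g]_{1,R}$. Using \eqref{eq:transport}, we have shown that
\[
\Psi(gg')=[f*K^{g'}]_{g',R}\le C[f]_{g',R}+C[f]_{1,R}.
\]
By Corollary \ref{cor:H}, $\int_\cB\Psi(gn\vt_t)\,dn\le C'_\eps e^{(\beta+\eps)t}\Psi(g)$ for all $R$ that are large in terms of $t$. The constant is independent of $t$ and $R$. Choose $t_0$ with $C'_\eps\le|\cB_1|e^{\eps t_0}$, and then fix such an $R$ for $t=t_0$. By \eqref{eq:upper} and \eqref{eq:lower}, $\Psi(g)$ is now comparable to $\|u_g\|_p^p$, uniformly in $g$. Lemma \ref{lem:iterate} completes the proof.
\end{proof}

For $F\in\cS(D)$ put $M_F(t)=\int_{N_1}\int_H|F(n\vt_txo)|^p\,dx\,dn$.

\begin{corollary}\label{cor:horo}
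Suppose that, on the support of $\widehat F$, the pair $(\xi_1,\xi')$ stays in a fixed compact subset of $(0,\infty)\times\Omega'^*$. Then
\[
M_F(t)\le C_\eps e^{(\kappa_1(p)-\nu+\eps)t}M_F(0),\qquad t\ge0 .
\]
\end{corollary}

\begin{proof}
For $\chi\in C_c^\infty(0,\infty)$ let $\Gamma(Z,Z')=\int\chi(\xi_1)e^{-2\xi_1\rho_1(Z,Z')}d\xi_1$. We claim that $\chi$ and $\phi$ can be chosen so that, for all such $F$,
\begin{equation}\label{eq:repro}
F(Z)=\int_{N_1}\int_H\Gamma(Z,nxo)\,\cK_\phi(Z,nxo)\,F(nxo)\,dx\,dn .
\end{equation}
The product $\Gamma\cK_\phi$ is an integral of $e^{-2\langle\xi,\rho\rangle}$ over $\Omega^*$. The points $nxo$ are those in \eqref{eq:points}, now with $\eta\in E$ and $y\in V$. Using \eqref{eq:exp}, apply Plancherel's theorem in $y$, the Fock reproducing formula in $\eta$, and integrate in $v'$. The determinant of $\langle\xi,\Phi\rangle$ is $\xi_1^{\nu-1}$ times a function of $\xi'$. So the right side of \eqref{eq:repro} is obtained from $F$ by the multiplier
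\[
\chi(\xi_1)e^{-2\xi_1}\xi_1^{1-\nu}\phi(\xi')C_1(\xi'),
\]
where $C_1$ is smooth and positive. We choose $\chi$ and $\phi$ so that this equals $1$ on the given compact set.

Let $u^n$ be the function \eqref{eq:u} built from $f(x)=F(nxo)$. The group $H$ does not move $(\zeta_1,z_1)$, and $|\Gamma(n'\vt_to,o)|\le C_M(1+|n'|)^{-M}$ for all $M$, uniformly in $t\ge0$. So \eqref{eq:repro} and H\"older's inequality give
\[
M_F(t)\le Ce^{mpt/4}\int_{N_1}\int_{N_1}(1+|n'|)^{-M}\|u^n_{n'\vt_t}\|_p^p\,dn'\,dn .
\]
Every $n_0\in N_1$ lies in $\vt_{-s}\cB\vt_s$ with $s=2\log(2+|n_0|)$. It is thus a product of $O(s)$ elements of a fixed compact subset of $G_1$, and \eqref{eq:transport} gives $\|u^n_{n_0}\|_p\le(2+|n_0|)^C\|u^n_1\|_p$. Cover $N_1$ by balls $n_0\cB$ with bounded overlap, apply Proposition \ref{prop:smoothing} with $g=n_0$, and take $M$ large. The inner integral is then at most $Ce^{(\beta+\eps)t}\int_H|F(nxo)|^pdx$, as required.
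\end{proof}

\begin{proposition}\label{prop:besov}
Let $\psi$ be a window, and let $s_j>\kappa_j(p)$ for all $j$. Then $\cN_1(F)\le C\cN_\psi(F)$ for $F\in\cS(D)$.
\end{proposition}

\begin{proof}
We use induction on $r$. Let $\psi'$ be a window on $\Omega'^*$, regarded also as a function of $\xi$; if $r=1$, let $\psi'=1$. Write $g=g_1g'$ with $g_1\in G_1$ and $g'\in G'$, so that $dg=dg_1\,dg'$. Apply the induction hypothesis to the restriction of $F\circ g_1$ to $D'$, and integrate in $g_1$. This gives $\cN_1(F)\le C\cN_{\psi'}(F)$.

Take a smooth partition $1=\chi_\infty(\xi_1)+\sum_{l\ge0}\chi(e^l\xi_1)$, where $\chi\in C_c^\infty(0,\infty)$ and $\chi_\infty$ vanishes near $0$. Put $\phi_\infty=\chi_\infty(\xi_1)\psi'(\xi')$ and $\phi_l=\chi(e^l\xi_1)\psi'(\xi')$. Lemma \ref{lem:window} applies to $\phi_\infty$ and to $\phi_0$.

For fixed $l$, parametrize $G$ by $g=\tau'\vt_tn\vt_lx$, with $\tau'\in G_0'$, $t\in\R$, $n\in N_1$ and $x\in H$. By Section \ref{ss:fib}(c),
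\[
\Delta^\bs(g)\,dg=e^{-(s_1-\nu)l}\,d\lambda(\tau',t)\,dn\,dx,
\]
where $\lambda$ does not depend on $l$. Since $\phi_l(\tau_v^*\vt_l^*\xi)=\phi_0(\xi)$, we have $\cV_{\phi_l}F(g)=F_{\tau',t}(n\vt_lxo)$, where $F_{\tau',t}=\phi_0(\partial)(F\circ\tau'\vt_t)$. Corollary \ref{cor:horo} gives
\[
\cN_{\phi_l}(F)^p=e^{-(s_1-\nu)l}\int M_{F_{\tau',t}}(l)\,d\lambda\le C_\eps e^{-(s_1-\kappa_1(p)-\eps)l}\cN_{\phi_0}(F)^p .
\]
For small $\eps$ we can sum the norms over $l$, and we obtain $\cN_{\psi'}(F)\le C\cN_\psi(F)$.
\end{proof}

\subsection{The implication (ii)$\Rightarrow$(i) in Theorem \ref{thm:main}}

Put
\[
\bA=\mathbf a+\frac{\al+\bd}p,\qquad \bB=\mathbf b+\bd-\frac{\al+\bd}p .
\]
Statement (i) says that the operator $T$ with the kernel
\begin{equation}\label{eq:T}
\Delta^\bA(g)\,\Delta^{-\bc}(go,g'o)\,\Delta^\bB(g')
\end{equation}
is bounded on $L^p(G)$. Statement (ii) says that
\begin{equation}\label{eq:AB}
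\bc=\bA+\bB,\qquad pA_j>\kappa_j(p),\qquad p'B_j>\kappa_j(p').
\end{equation}
Passing to the adjoint interchanges $(\bA,p)$ and $(\bB,p')$.

Assume \eqref{eq:AB}. Then $c_j>\nu_j+m_j/2$, so Lemma \ref{lem:known}(i) applies. Fix a window $\psi$. For $\phi,\phi'\in\{1,\psi\}$, let $T_{\phi,\phi'}$ have the kernel
\[
\Delta^\bA(g)\Delta^\bB(g')\int_{\Omega^*}\phi(\tau^*\xi)\phi'(\tau'^*\xi)e^{-2\langle\xi,\rho(go,g'o)\rangle}\Delta_*^\bc(\xi)\,d^*\xi,
\]
where $g\in N\tau$ and $g'\in N\tau'$. Thus $T$ is a multiple of $T_{1,1}$. These kernels depend only on $g'^{-1}g$. That of $T_{\psi,\psi}$ is compactly supported in the $G_0$-variable and rapidly decreasing in the $N$-variable. So $T_{\psi,\psi}$ is bounded on $L^p(G)$.

For $f\in C_c(G)$, the function $F=\Delta^{-\bA}T_{1,\phi'}f$ is holomorphic on $D$, and $\Delta^\bA\cV_\psi F=T_{\psi,\phi'}f$. If $\phi'=\psi$, then $F\in\cS(D)$, and Proposition \ref{prop:besov} with $\bs=p\bA$ shows that $T_{1,\psi}$ is bounded. The same argument for $(\bB,p')$, followed by duality, shows that $T_{\psi,1}$ is bounded on $L^p(G)$.

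Now let $\phi'=1$, so that $\cN_\psi(F)\le C\|f\|_p$. For compact $O\subset G_0$, the function $F_O=\int_O\psi(\tau^*\partial)F\,d\tau$ belongs to $\cS(D)$. It tends to $F$ pointwise as $O$ increases to $G_0$. Each $\psi(\tau^*\partial)$ is a convolution in $\operatorname{Re}z$ with a function of fixed $L^1$ norm. On the coset $N\tau_0$, only those $\tau$ for which $\tau_0^{-1}\tau$ lies in a fixed compact set contribute to $\cV_\psi F_O$. Hence $\cN_\psi(F_O)\le C\cN_\psi(F)$. Proposition \ref{prop:besov} and Fatou's lemma give $\cN_1(F)\le C\|f\|_p$, which is (i).\qed

\section{Proof of necessity}

Suppose that the operator $T$ with kernel \eqref{eq:T} is bounded on $L^p(G)$. We must prove \eqref{eq:AB}.

\subsection{Reduction to the first index}

\begin{lemma}\label{lem:restrict}
Let $G_2$ and $G_3$ be closed subgroups of $G$, with their left Haar measures. The kernel \eqref{eq:T} defines a bounded operator from $L^p(G_2)$ to $L^p(G_3)$.
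\end{lemma}

\begin{proof}
Let $O$ be a compact neighbourhood of the identity. If $\Delta^{-\bA}f$ is holomorphic, the mean value inequality gives $|f(g)|^p\le C\int_{gO}|f|^p$. The set of $g\in G_3$ for which $gO$ contains a given point lies in a left translate of $G_3\cap OO^{-1}$. Hence $\|f\|_{L^p(G_3)}\le C\|f\|_{L^p(G)}$, and $T$ maps $L^p(G)$ to $L^p(G_3)$. Now apply the same argument to the adjoint of this map.
\end{proof}

Conjugating $T$ by left translation by $g$ multiplies it by $\Delta^{\bA+\bB-\bc}(g)$ and preserves its norm. So $\bc=\bA+\bB$. Lemma \ref{lem:restrict} with $G_2=\{1\}$ and $G_3=G$, together with Lemma \ref{lem:known}(ii), gives $pA_j>\nu_j+m_j/2$. By duality $p'B_j>\nu_j+m_j/2$, and hence $c_j>m_j/2$.

By duality again, it remains to prove $pA_j>\kappa_j(p)$ when $p>2$ and $m_j>0$. Lemma \ref{lem:restrict} with $G_2=G_3=G'$ shows that the corresponding operator on $D'$ is bounded. By induction on $r$, we need only treat $j=1$. So let $m>0$ and $\sigma=p/2-1>0$, and put
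\[
\beta_0=pA_1-\nu-mp/4 .
\]

\subsection{Gaussian test functions}

\begin{proposition}\label{prop:gauss}
For every $\omega$-isotropic subspace $L\subset W$,
\[
\int_0^\infty e^{-\beta_0t}\int_\cB\det(P_{n\vt_t}|_L)^{-\sigma/2}\,dn\,dt<\infty,
\]
where $P|_L$ is the restriction of the quadratic form of $P$ to $L$.
\end{proposition}

\begin{proof}
\emph{Step I: fixing the central frequency.} Integrate in $\xi_1$ and $v$ in Lemma \ref{lem:known}(i). This gives
\[
\Delta^{-\bc}(Z,Z')=\rho_1(Z,Z')^{-c_0}\int_{\Omega'^*}K_{\xi'}(Z,Z')\,C_2(\xi')\,d\xi',
\]
with $c_0$ real and $C_2$ smooth and positive. Use Lemma \ref{lem:restrict} with $G_2=H$ and $G_3=HG_1$, and test on
\[
f_\eps(w,y)=f(w)e^{i\langle\xi_0,y\rangle}\chi(\eps y),\qquad f\in C_c(W),\quad 0\neq\widehat\chi\in C_c^\infty.
\]
Integration in $y$ localizes $\xi'$ to within $O(\eps)$ of $\xi_0$. For $g\in G_1$, the modulus of the image at the point $(w,y/\eps)g$ therefore tends to
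\[
C|\chi(y)|\,\Delta_1(g)^{A_1}|\rho_1(go,o)|^{-c_0}|u(wgo)|,\qquad u=\int_WK_{\xi_0}(\cdot,w'o)f(w')\,dw' .
\]
For $g=n\vt_t$ with $n\in\cB$ and $t\ge0$, the factor $|\rho_1(go,o)|$ is bounded above and below. Rescaling $y$ and using Fatou's lemma, we obtain
\[
\int_0^\infty e^{-(pA_1-\nu)t}\int_\cB\int_W|u(wn\vt_to)|^p\,dw\,dn\,dt\le C\|f\|_p^p .
\]
This extends to all $f\in L^p(W)$ by approximation.

Let $\mathcal H$ be the Hilbert space with reproducing kernel $K_{\xi_0}$. Translation defines a unitary representation $\pi$ of $H$ on $\mathcal H$, in which $y\in V'$ acts by $e^{-i\langle\xi_0,y\rangle}$. Put $k_g=\Delta_1(g)^{m/4}K_{\xi_0}(\cdot,go)$. By Lemma \ref{lem:kernel}(ii), each $u\in\mathcal H$ arises as above from $f(w)=u(wo)/C(\xi_0)$. Hence
\begin{equation}\label{eq:hilbert}
\int_0^\infty e^{-\beta_0t}\int_\cB\int_W|\langle u,\pi(w)k_{n\vt_t}\rangle|^p\,dw\,dn\,dt\le C\int_W|\langle u,\pi(w)k_1\rangle|^p\,dw .
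\end{equation}
The assertion to be proved does not depend on the inner product of $W$. By Lemma \ref{lem:kernel}(i), we can choose it so that $\langle\pi(w)k_g,k_g\rangle=Ce^{-\langle P_gw,w\rangle}$.

\emph{Step II: positive operators.} For $S>0$ put
\[
\mathcal R_S=\int_We^{-\langle Sw,w\rangle}\pi(w)\,dw.
\]
Suppose that $\langle Sw,w\rangle$ is one quarter of the sum of the squares of the coordinates in some symplectic basis. Then $\mathcal R_S$ is a positive multiple of an orthogonal projection. This is the main step in the proof of the Stone-von Neumann theorem \cite[Theorem 1.50]{Fo}. If $S'\ge S$, then $e^{-\langle(S'-S)w,w\rangle}$ is the Fourier transform of a probability measure. So $\mathcal R_{S'}$ is an average of the operators $\pi(w)\mathcal R_S\pi(w)^{-1}$, and it is positive too.

Extend a basis of $L$ to a symplectic basis of $W$. For $\Lambda\ge1$, let $S_\Lambda$ correspond to the diagonal quadratic form with coefficient $1/(4\Lambda)$ on the basis of $L$ and $\Lambda/4$ on all the other basis vectors. Rescaling the basis of $L$ and the dual vectors shows that $\mathcal R_{S_\Lambda}\ge0$.

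\emph{Step III: randomization.} Apply \eqref{eq:hilbert} to finite sums $\sum\pm\mathcal R_{S_\Lambda}^{1/2}u_i$, where $(u_i)$ is an orthonormal basis of $\mathcal H$. By Khintchine's inequality and monotone convergence, \eqref{eq:hilbert} remains true with $|\langle u,\pi(w)k_g\rangle|^2$ replaced on both sides by
\[
\langle\mathcal R_{S_\Lambda}\pi(w)k_g,\pi(w)k_g\rangle=C\int_We^{-\langle(S_\Lambda+P_g)w',w'\rangle+i\omega(w,w')}\,dw'.
\]
The integral in $w$ of the $(p/2)$th power of this Gaussian is $C\det(S_\Lambda+P_g)^{-\sigma/2}$. Thus
\[
\int_0^\infty e^{-\beta_0t}\int_\cB\bigg(\frac{\det(S_\Lambda+P_{n\vt_t})}{\det(S_\Lambda+I)}\bigg)^{-\sigma/2}dn\,dt\le C,
\]
with $C$ independent of $\Lambda$. As $\Lambda\to\infty$, the quotient tends to $\det(P_{n\vt_t}|_L)$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{The implication (i)$\Rightarrow$(ii) in Theorem \ref{thm:main}}

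We have to show that
\begin{equation}\label{eq:goal}
\beta_0>\frac{\sigma k+\delta_k}2-\nu,\qquad 0\le k\le m.
\end{equation}
For $k=0$ this is Proposition \ref{prop:gauss} with $L=0$.

Let $k\ge1$. By Lemma \ref{lem:sigma}(i), there is an isotropic $L$ with $\dim\Sigma_k(L)=\delta_k$. Since $\Sigma_k(\Ad(n)L)=n\Sigma_k(L)$, we may assume that $\Sigma=\Sigma_k(L)\cap\cB_1$ has dimension $\delta_k$. For $n\in\Sigma$, choose an orthonormal basis of $\Ad(n)^{-1}L$ adapted to its intersections with $W^-$ and $W^-\oplus W^0$. Hadamard's inequality gives
\[
\det(P_{n\vt_t}|_L)\le Ce^{-t\ind_L(n)}\le Ce^{-kt}.
\]
The same bound holds at all points $n'$ within distance $e^{-t/2}$ of $n$, because then $n'\vt_t\in n\vt_t\cB_1$. By Lemma \ref{lem:sigma}(iii), $\Sigma$ contains at least $ce^{\delta_kt/2}$ points at mutual distances greater than $2e^{-t/2}$. So the bound holds on a subset of $\cB$ of measure at least $ce^{(\delta_k/2-\nu)t}$. Proposition \ref{prop:gauss} now gives \eqref{eq:goal}.\qed

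\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
By Lemma \ref{lem:known}(iii), we apply \eqref{eq:AB} with $p\bA=p'\bB=\al+\bd$. The conditions become $\alpha_j+d_j>\kappa_j(\max(p,p'))$. They hold automatically when $m_j=0$. For $m_j>0$, solving for $\max(p,p')$ gives the stated bound.
\end{proof}

For tube domains the invariants take their largest possible values.

\begin{corollary}
If $E=0$, then $\delta_{j,k}=\nu_j-1$ for $1\le k\le m_j$, and
\[
p_\al=\min_{j:\,m_j>0}\min\Big\{4+\frac{4(\alpha_j+1)}{m_j},\ 3+\frac{2\alpha_j+\nu_j+3}{m_j}\Big\}.
\]
\end{corollary}

\begin{proof}
The subspace $L=W_j\cap\g_0$ lies between $W_j^-$ and $W_j^-\oplus W_j^0$. It is invariant under the group $N_j\cap G_0$, which has dimension $\nu_j-1$. So $\ind_L=m_j$ on this group, and Lemma \ref{lem:sigma}(iii) gives $\delta_{j,k}=\nu_j-1$. Only $k=0$ and $k=m_j$ then matter in $\kappa_j$.
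\end{proof}

For an irreducible symmetric cone and a scalar weight, the minimum is attained at $j=1$, and one gets the range conjectured in \cite{BBGRS}.

Domains of type II behave differently, already in rank two. Let $m,b\ge1$ be integers, let $\iota:\R^m\to\C^l$ be a real linear isometry, and put
\[
\Omega=\{(y_1,u,y_2)\in\R\times\R^m\times\R:\ y_1>0,\ y_1y_2>|u|^2\}.
\]
On $E=\C^b\oplus(\C^l\otimes\C^b)$ define
\[
\Phi(\zeta_1\oplus\zeta')=(|\zeta_1|^2,\Phi_U,|\zeta'|^2),\qquad
\langle\Phi_U,v\rangle=\operatorname{Re}\langle\zeta',\iota v\otimes\zeta_1\rangle\quad(v\in\R^m).
\]
The resulting Siegel domain $D_{\iota,b}$ is homogeneous. Indeed, $\Phi$ is equivariant for the separate dilations of $\zeta_1$ and $\zeta'$, and for the maps $\tau_v(\zeta_1\oplus\zeta')=\zeta_1\oplus(\zeta'+\iota v\otimes\zeta_1)$, with $Q(v)=|v|^2$. Its root multiplicities depend only on $m$, $l$ and $b$.

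\begin{corollary}\label{cor:family}
Let $k_0$ be the nullity of the form $\operatorname{Im}\langle\iota v,\iota v'\rangle$ on $\R^m$. The unweighted Bergman projection of $D_{\iota,b}$ is bounded on $L^p$, $1<p<\infty$, if and only if
\[
\max(p,p')<\min\Big\{4+\frac4m,\ \ 3+\frac{2b+4}m,\ \ 2+\frac{2m+2b+8}{m+k_0}\Big\}.
\]
\end{corollary}

\begin{proof}
We have $m_1=m$, $m_2=0$, $\nu_1=b+1$ and $d_1=m+b+2$. Identify $W^-$ with $\R^m$, so that $[v,\zeta]=\iota v\otimes\zeta$ for $\zeta\in E_1=\C^b$. Up to a nonzero constant,
\[
\omega([\zeta,v],[\tilde\zeta,v'])=\operatorname{Im}\big(\langle\iota v,\iota v'\rangle\langle\zeta,\tilde\zeta\rangle\big).
\]
For $\zeta=\tilde\zeta\ne0$ this form has nullity $k_0$. By Lemma \ref{lem:sigma}(ii), $\Sigma_k(L)$ has at most one point when $k>k_0$, and so $\delta_k=0$ for these $k$.

Let $X\subset W^-$ be the null space, and put $L=X\oplus\operatorname{span}_\R[\R^b,X]$. For real $\zeta,\tilde\zeta$ and $v\in X$, the displayed formula shows that the vector $[\tilde\zeta,[\zeta,v]]\in W^+$ is $\omega$-orthogonal to $W^-$. It is therefore zero. Thus $L$ is invariant under $\exp\R^b$, and $\ind_L=k_0$ on this group. By Lemma \ref{lem:sigma}(iii), $\delta_k=b$ for $1\le k\le k_0$.

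Only $k=0$, $k=m$ and $k=k_0$ matter in Theorem \ref{thm:proj}. For $0<k_0<m$ they give the three stated numbers. If $k_0=0$, the third number exceeds the first. If $k_0=m$, the second exceeds the third. So the formula holds in all cases.
\end{proof}

For $m=10$, $b=2$ and $k_0=8$, the three numbers are $22/5$, $19/5$ and $34/9$. The last is the smallest, so the intermediate values of $k$ cannot be omitted from Theorem \ref{thm:proj}, even without weights.

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Take $m=l=2$ and $b=1$, so that $D_{\iota,1}\subset\C^7$. Identify $\R^2$ with $\C$, and let $D_\theta$ correspond to $\iota v=(v\cos\theta,\bar v\sin\theta)$. Then
\[
\operatorname{Im}\langle\iota v,\iota v'\rangle=\cos2\theta\,\operatorname{Im}(v\overline{v'}).
\]
So $k_0=0$ for $\theta<\pi/4$, and $k_0=2$ for $\theta=\pi/4$. Corollary \ref{cor:family} gives the critical exponents $6$ and $11/2$.
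\end{proof}

\end{document}
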